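\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[parfill]{parskip}
\usepackage[margin=1.16in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\il}{\varprojlim}
\newcommand{\lra}{\longrightarrow}
\newcommand{\res}{\operatorname{res}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Movability, homotopy quotients and base points in shape theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shape theory, movability, fundamental pro-groups, homotopy quotients, group cohomology, tiling spaces.}

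\begin{document}

\begin{abstract}
We prove that every movable continuum is pointed movable at each of its points, answering a question which goes back to Borsuk. No assumption is made on dimension or metrisability. More generally, we show that the fundamental pro-group of a continuum satisfies the Mittag-Leffler condition if the continuum is $n$-movable for every $n$, or if it is shape dominated, in the unpointed sense, by a pointed $1$-movable continuum. The proofs form the homotopy quotient of an approximating polyhedron by a self-map and examine its cohomology with twisted coefficients. It follows that one-point unions of movable continua are movable, and that every movable metric continuum has the shape of a locally connected one. Examples show that our quantitative statement is sharp, and that the main result fails for towers of infinite graphs.
\end{abstract}

\maketitle

\section{Introduction}

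Shape Theory studies a compact space through the polyhedra which approximate it. The invariants so obtained are inverse systems of groups, and much can be lost on passing to their limits: the dyadic solenoid, for instance, has a non-trivial fundamental pro-group whose limit is trivial. In 1969 Borsuk \cite{Bor69} singled out the \emph{movable} compacta as a class in which such behaviour should not occur. Movability asks that a sufficiently fine approximant can be pushed, by a homotopy inside a coarser one, into approximants as fine as we please. It has become one of the basic hypotheses of the subject \cite{Bor75, DS78, MS}.

In this article we consider the role of the base point in this definition. Homotopy groups need base points, and the theorems which concern them assume \emph{pointed} movability \cite{Bor70}, in which the homotopies hold a chosen point still. Whether every movable continuum is pointed movable is a question dating from the early years of the theory; see \cite{Bor75, MS} and the problem list of Dydak and Segal \cite{DS90}. The difference between the two notions is known to lie entirely in the fundamental pro-group. A movable continuum is pointed movable precisely when this pro-group satisfies the Mittag-Leffler condition, a property also called \emph{pointed $1$-movability}.

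The difficulty is that a free homotopy acts on fundamental groups by conjugation, and a subgroup may be conjugate to a proper subgroup of itself. Dydak \cite{Dyd77} exploited this to construct a continuum which is $1$-movable but not pointed $1$-movable. The same phenomenon produces homotopy idempotents which do not split \cite{FH}. In the positive direction, Hastings and Heller \cite{HH} proved that homotopy idempotents on finite dimensional complexes do split. This settles the question for continua which are shape dominated by a polyhedron, and it is the closest earlier result that we know. A general movable continuum, however, provides no idempotent to which their theorem could be applied.

Our main result, Theorem \ref{thm: main}, is that \emph{every movable continuum is pointed movable at each of its points}. It is deduced from a quantitative statement, Theorem \ref{thm: quantitative}: if an $n$-movable continuum fails the Mittag-Leffler condition at some approximant, then that approximant has dimension at least $n+1$, and its fundamental group has cohomological dimension at least $n+1$. Our second result, Theorem \ref{thm: domination}, is that \emph{pointed $1$-movability is inherited under unpointed shape domination}. Here the dominating continuum need not be a polyhedron, or even movable.

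The method has a parallel in the work of Hunton and Walton \cite{HW} on aperiodic tilings. They study a symmetry of a tiling space by forming the homotopy quotients of its approximants. The fundamental pro-group of the quotient is an extension, their topological space pro-group, and its cohomology is computed with coefficients twisted by the symmetry. For planar tilings their rotational hull fibres over a circle, and the coinvariants of the cohomology of the fibre reappear one degree higher \cite[Section 6.3]{HW}.

We work with the self-maps of approximants which movability supplies. Such a map need not be invertible, but it is a symmetry in the sense that it commutes, up to free homotopy, with the projection to a coarser approximant. Its homotopy quotient therefore maps to that approximant. In Section \ref{sec: quotients} we show that, if the Mittag-Leffler condition fails, the image of the fundamental group of the quotient is an extension of $\Z$. In Section \ref{sec: cohomology} we twist the coefficients by this copy of $\Z$, and so turn any cohomology class which survives in the system into one of the next degree. This cannot continue past the dimension of a fixed approximant. The plan of obtaining a contradiction from classes of ever higher degree is due to Hastings and Heller; it is the twisted cohomology of the quotient which lets us do without an idempotent.

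Definitions are collected in Section \ref{sec: expansions}. The main theorems are proved in Section \ref{sec: progroups}, which also contains their consequences for one-point unions, for the shapes of locally connected continua and for topological space groups. The examples of Section \ref{sec: examples} show that the bound $n+1$ cannot be improved and that finiteness of the approximants is essential.

\section{Continua, expansions and movability}\label{sec: expansions}

We recall what we need of Shape Theory, following \cite{MS}. A \emph{continuum} is a non-empty compact connected Hausdorff space, and a \emph{complex} is a CW complex. The symbol $\simeq$ always denotes \emph{free} homotopy. Base points of complexes are vertices. Any map between connected pointed complexes is freely homotopic to a pointed map, and any pointed map is homotopic, relative to the base point, to a cellular one.

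A continuum $X$ is the limit of an inverse system of finite connected complexes $X_\lambda$, its \emph{approximants}, indexed by a directed set. We write $p_{\lambda\mu}\colon X_\mu\to X_\lambda$, for $\lambda\leqslant\mu$, for the structure maps, and $p_\lambda\colon X\to X_\lambda$ for the projections. Given $x\in X$, we may arrange that each $p_\lambda(x)$ is a vertex, and we take it as the base point of $X_\lambda$. Such a system is an \emph{expansion} of both $X$ and $(X,x)$ \cite[Chapter I]{MS}. In particular, for any complex $P$:
\begin{enumerate}
\item[(E1)] every map $X\to P$ is homotopic to $hp_\lambda$ for some $\lambda$ and some $h\colon X_\lambda\to P$;
\item[(E2)] if $hp_\lambda\simeq h'p_\lambda$, then $hp_{\lambda\mu}\simeq h'p_{\lambda\mu}$ for some $\mu\geqslant\lambda$.
\end{enumerate}
A \emph{shape morphism} $a\colon X\to Z$ assigns to each homotopy class $h\colon Z\to P$ into a complex a homotopy class $ha\colon X\to P$, compatibly with maps between complexes. We say $X$ is \emph{shape dominated} by $Z$ if there are shape morphisms $a\colon X\to Z$ and $b\colon Z\to X$ with $ba$ the identity. No base points are involved here.

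The properties in the next two definitions do not depend on the choice of expansion.

\begin{definition}\label{def: movable}
A continuum $X$ is \emph{movable} if for each $\lambda$ there is $\mu\geqslant\lambda$ such that, for every $\nu\geqslant\mu$, there is a map $r\colon X_\mu\to X_\nu$ with
\[
p_{\lambda\nu}\,r\simeq p_{\lambda\mu}.
\]
We call $\mu$ a \emph{movability index} for $\lambda$. For $n\geqslant 1$, we say $X$ is \emph{$n$-movable} if the same holds with $r$ and the homotopy defined only on the $n$-skeleton of $X_\mu$. It is \emph{pointed movable at $x$}, or \emph{pointed $n$-movable at $x$}, if the maps and homotopies can be taken to preserve base points.
\end{definition}

\begin{definition}
The fundamental pro-group of $(X,x)$ \emph{stabilises at $\lambda$} if there is $\mu\geqslant\lambda$ such that $\pi_1(X_\nu)$ and $\pi_1(X_\mu)$ have the same image in $\pi_1(X_\lambda)$ for all $\nu\geqslant\mu$. It is \emph{Mittag-Leffler} if it stabilises at every $\lambda$.
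\end{definition}

A connected graph is homotopy equivalent to a wedge of circles, so the Mittag-Leffler condition is the same as pointed $1$-movability at $x$. The following reduction is well known; see \cite{DS78, MS}. We give the proof to show that it needs no metrisability.

\begin{proposition}\label{prop: correction}
If $X$ is movable and the fundamental pro-group of $(X,x)$ is Mittag-Leffler, then $X$ is pointed movable at $x$.
\end{proposition}

\begin{proof}
Given $\lambda$, choose $\kappa\geqslant\lambda$ beyond which the images in $\pi_1(X_\lambda)$ are constant, and let $\mu$ be a movability index for $\kappa$. For $\nu\geqslant\mu$, take a pointed map $r\colon X_\mu\to X_\nu$ and a free homotopy from $p_{\kappa\mu}$ to $p_{\kappa\nu}r$. The base point traces a loop $\sigma$ in $X_\kappa$. By the choice of $\kappa$ there is a loop $\sigma'$ in $X_\nu$ with $[p_{\lambda\nu}\sigma']=[p_{\lambda\kappa}\sigma]$.

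Use the homotopy extension property to deform $r$ to a pointed map $r'$ while the base point runs backwards along $\sigma'$. Projecting the two homotopies to $X_\lambda$ and concatenating them gives a homotopy from $p_{\lambda\mu}$ to $p_{\lambda\nu}r'$ in which the base point traces a null-homotopic loop. Such a homotopy may be replaced by a pointed one.
\end{proof}

\section{Homotopy quotients}\label{sec: quotients}

In this section we introduce the quotient spaces used in the proofs, and describe the image of their fundamental groups. One self-map would suffice for the study of movability, but for domination we need a pair of maps.

\begin{definition}
Let $u,v\colon Y'\to Y$ be pointed cellular maps of finite connected complexes. Their \emph{homotopy quotient} is the finite complex
\[
T(u,v)=\big(Y\sqcup (Y'\times[0,1])\big)\big/\big((y,0)\sim u(y),\ (y,1)\sim v(y)\big).
\]
\end{definition}

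A map $f\colon Y\to P$ extends over $T(u,v)$ if and only if $fu\simeq fv$. The base point of $Y'$ sweeps out a loop $s$ in $T(u,v)$. By van Kampen's theorem, $\pi_1(T(u,v))$ is generated by $s$ and the image of $\pi_1(Y)$, and
\begin{equation}\label{eq: relation}
s^{-1}\,u_*(y)\,s=v_*(y)\qquad\text{for all } y\in\pi_1(Y').
\end{equation}

\begin{remark}
If $Y'=Y$ and $u$ is the identity, then $T(u,v)$ is the mapping torus of $v$. If moreover $v$ is a homeomorphism, it is the Borel construction $(Y\times\R)/\Z$. The rotational hull of a planar tiling arises from the translational hull in just this way, with $v$ a generator of the point group \cite[Section 4]{HW}.
\end{remark}

For a group $G$, let $BG$ be a pointed Eilenberg--Mac Lane complex $K(G,1)$.

\begin{definition}\label{def: compressing}
Let $F\colon T(u,v)\to BG$ be a pointed map, with restriction $f$ to $Y$, and put $H=f_*\pi_1(Y)$. We call $F$ \emph{compressing} if
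\[
(fu)_*\pi_1(Y')=H\qquad\text{and}\qquad (fv)_*\pi_1(Y')\neq H.
\]
\end{definition}

\begin{proposition}\label{prop: extension}
Let $F$ be compressing, let $K\leqslant G$ be the image of $F_*$, and put $g=F_*(s)$. Then there is an extension
\[
1\lra N\lra K\stackrel{\theta}{\lra}\Z\lra 0
\]
with $\theta(H)=0$ and $\theta(g)=1$.
\end{proposition}

\begin{proof}
By Equation \ref{eq: relation}, $g^{-1}Hg=(fv)_*\pi_1(Y')$, which is a proper subgroup of $H$. The groups $g^jHg^{-j}$ therefore increase with $j$. Their union $N$ is a subgroup which contains $H$ and is normalised by $g$. As $K$ is generated by $H$ and $g$, the subgroup $N$ is normal and $K/N$ is generated by the class of $g$.

Suppose $g^m\in N$ for some $m\geqslant1$. Then $g^m\in g^jHg^{-j}$ for some $j$, and so $g^m\in H$. This gives $H=g^{-m}Hg^m\subseteq g^{-1}Hg$, a contradiction. Thus $K/N$ is infinite cyclic.
\end{proof}

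\section{Cohomology}\label{sec: cohomology}

We now compare the cohomology of a compressing quotient with that of $Y$. A $G$-module $M$ determines a local system on $BG$, and hence on any complex mapping to $BG$; all of these will be denoted by $M$. A free homotopy between two maps gives an isomorphism between the local systems which they pull back, and this isomorphism matches up the pulled back cohomology classes. In particular, whether a class pulls back to zero depends only on the free homotopy class of the map.

\subsection{Essential maps}

\begin{definition}
Let $h\colon Z\to P$ be a map from a continuum to a complex, let $M$ be a local system on $P$, and let $\alpha\in H^k(P;M)$. We say that $h$ \emph{kills} $\alpha$ if $h$ is homotopic to a composite $Z\to Q\stackrel{h'}{\to}P$, with $Q$ a finite complex and $h'^*\alpha=0$.
\end{definition}

This says that $\alpha$ vanishes in the \v{C}ech cohomology of $Z$. If $Z$ is a finite complex, it says simply that $h^*\alpha=0$.

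\begin{lemma}\label{lem: kills}
Let $h\colon Z\to P$ be as above.
\begin{enumerate}
\item Let $(Z_m,q_{mm'},q_m)$ be an expansion of $Z$, and suppose $h\simeq h_mq_m$. Then $h$ kills $\alpha$ if and only if $(h_mq_{mm'})^*\alpha=0$ for some $m'\geqslant m$.
\item The classes killed by $h$ form a subgroup, and are carried to killed classes by homomorphisms of local systems.
\item For a map of complexes $w\colon P\to P'$, the map $wh$ kills $\alpha'$ if and only if $h$ kills $w^*\alpha'$.
\item If $h$ kills $\alpha$, then so does $h\varphi$ for every shape morphism $\varphi$ from a continuum to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition in (1) is clearly sufficient. Conversely, given a factorisation through $Q$, property (E1) factors $Z\to Q$ through an approximant. Property (E2) then shows that $h_mq_{mm'}$ factors through $h'$, up to homotopy, for some $m'$. Parts (2) and (3) follow from (1), as the index set is directed. For (4), compose $Z\to Q$ with $\varphi$.
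\end{proof}

\begin{definition}
A map $h\colon Z\to BG$ from a continuum is \emph{$k$-essential} if there is a $G$-module $M$ and a class in $H^k(G;M)$ which $h$ does not kill.
\end{definition}

Every such map is $0$-essential, by the class $1\in H^0(G;\Z)$. If a composite $h\varphi$ is $k$-essential then so is $h$, by Lemma \ref{lem: kills}(4). The next lemma uses the universal class of Berstein and \v{S}varc, for which see \cite{DR}.

\begin{lemma}\label{lem: universal}
Let $f\colon X_\lambda\to BG$ be a map from an approximant of $X$. If $fp_{\lambda\mu}$ is $k$-essential for every $\mu\geqslant\lambda$, then $fp_\lambda\colon X\to BG$ is $k$-essential.
\end{lemma}

\begin{proof}
Take a free resolution $C_*$ of $\Z$ over $\Z G$, and put $U=C_k/\partial C_{k+1}$. The quotient map $C_k\to U$ is a cocycle through which every $k$-cocycle factors. So every class in any $H^k(G;M)$ is the image of its class $\omega\in H^k(G;U)$ under a homomorphism $U\to M$. By hypothesis, then, $(fp_{\lambda\mu})^*\omega\neq0$ for all $\mu$. Now apply Lemma \ref{lem: kills}(1).
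\end{proof}

\subsection{Raising the degree}

The following is the central step of the article. On a first reading one may take $Z=Y'=Y$, with $u$ and $q$ the identity and $\varphi=v$, which is the case needed for movability.

\begin{theorem}\label{thm: raising}
Let $F\colon T(u,v)\to BG$ be compressing, with restriction $f$ to $Y$. Let $Z$ be a continuum, $q\colon Z\to Y'$ a map and $\varphi\colon Z\to Z$ a shape morphism such that
\[
vq\simeq uq\varphi.
\]
If $fuq$ is $k$-essential, then $F$ is $(k+1)$-essential.
\end{theorem}

\begin{proof}
Write $T=T(u,v)$, and take $K$, $g$ and $\theta$ as in Proposition \ref{prop: extension}. Let $\alpha\in H^k(G;M)$ be a class which $fuq$ does not kill. Make $W=M\otimes\Z[t,t^{-1}]$ into a $K$-module by
\[
\gamma\cdot(m\,t^j)=(\gamma m)\,t^{j+\theta(\gamma)},\qquad \gamma\in K.
\]
We have a short exact sequence of $K$-modules
\[
0\lra W\stackrel{t-1}{\lra}W\stackrel{\varepsilon}{\lra}M\lra0,
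\]
where $\varepsilon$ sets $t=1$. Since $F_*$ has image $K$, this is also an exact sequence of local systems on $T$. Let $\beta$ denote its connecting homomorphism, either for $T$ or for $K$. We claim that
\begin{equation}\label{eq: nonzero}
\beta(F^*\alpha)\neq0\quad\text{in } H^{k+1}(T;W).
\end{equation}

Suppose not. Then $F^*\alpha=\varepsilon_*\xi$ for some $\xi\in H^k(T;W)$. As $\theta(H)=0$, the restriction of $W$ to $Y$ is the direct sum of the local systems $Mt^j$. As $Y$ is a finite complex, its cohomology commutes with direct sums of coefficients. Hence
\[
\xi|_Y=\sum_{j\in\Z}\xi_j\,t^j,\qquad\qquad \sum_{j\in\Z}\xi_j=f^*\alpha,
\]
where the classes $\xi_j\in H^k(Y;M)$ vanish for all but finitely many $j$.

The cylinder $Y'\times[0,1]$ is a homotopy in $T$ from $u$ to $v$, along which the base point traces $s$. So $u^*(\xi|_Y)$ is the image of $v^*(\xi|_Y)$ under the isomorphism of local systems $v^*W\to u^*W$ given by the action of $g$. This action sends $m\,t^j$ to $(gm)\,t^{j+1}$. Comparing the coefficients of $t^j$ gives
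\begin{equation}\label{eq: recursion}
u^*\xi_j=g_\sharp\, v^*\xi_{j-1}\qquad\text{for all } j\in\Z,
\end{equation}
where $g_\sharp$ is induced by the isomorphism $v^*M\to u^*M$, $m\mapsto gm$.

We now use Lemma \ref{lem: kills}. Suppose $uq$ kills $\xi_{j-1}$. Then so does $uq\varphi\simeq vq$, and so $q$ kills $v^*\xi_{j-1}$. By Equation \ref{eq: recursion}, $q$ kills $u^*\xi_j$, that is, $uq$ kills $\xi_j$. Since $\xi_j=0$ for all sufficiently negative $j$, induction shows that $uq$ kills every $\xi_j$, and hence their sum $f^*\alpha$. Thus $fuq$ kills $\alpha$, contrary to our choice. This proves the claim.

It remains to pass from $K$ back to $G$. Lift $F$ to a pointed map $\widehat F\colon T\to BK$, where $BK\to BG$ is the covering associated to $K$. By naturality, $\beta(F^*\alpha)=\widehat F^*\beta(\res^G_K\alpha)$. Let $W'=\hom_{\Z K}(\Z G,W)$ be the coinduced $G$-module, and $\mathrm{ev}\colon W'\to W$ evaluation at $1$. Shapiro's lemma \cite[Chapter III]{Bro} says that
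\[
\mathrm{ev}_*\circ\res^G_K\colon H^{k+1}(G;W')\lra H^{k+1}(K;W)
\]
is an isomorphism. Let $\alpha'$ be the class which it sends to $\beta(\res^G_K\alpha)$. Then $\mathrm{ev}_*F^*\alpha'=\beta(F^*\alpha)$, which is non-zero by Equation \ref{eq: nonzero}. So $F^*\alpha'\neq0$, as required.
\end{proof}

\begin{remark}
For a mapping torus, the class $\beta(F^*\alpha)$ is, up to sign, the image of $f^*\alpha$ under the inclusion of the coinvariants of $H^k(Y;W)$ in $H^{k+1}(T;W)$. This is the term which appears in \cite[Section 6.3]{HW}, and the twist by $t$ is what prevents our class from vanishing there. The result should also be compared with the calculations of the cohomological dimension of HNN extensions in \cite{Bie}.
\end{remark}

\section{Fundamental pro-groups}\label{sec: progroups}

We can now prove the main results. Throughout the first two subsections, $(X,x)$ is a pointed continuum with a chosen expansion. Given an index $\lambda$, we put $G=\pi_1(X_\lambda)$ and choose a pointed map $f_\lambda\colon X_\lambda\to BG$ inducing the identity on fundamental groups. For $\mu\geqslant\lambda$ we write
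\[
f_\mu=f_\lambda p_{\lambda\mu}\colon X_\mu\to BG,\qquad\qquad H_\mu=(f_\mu)_*\pi_1(X_\mu)\leqslant G.
\]
The subgroups $H_\mu$ decrease as $\mu$ increases. Failure to stabilise at $\lambda$ means that
\begin{equation}\label{eq: failure}
\text{for every }\mu\geqslant\lambda\text{ there is }\nu\geqslant\mu\text{ with }H_\nu\subsetneq H_\mu.
\end{equation}

\subsection{Movable continua}

\begin{theorem}\label{thm: quantitative}
Suppose that $X$ is $n$-movable, where $n\geqslant1$, and that its fundamental pro-group does not stabilise at $\lambda$. Then $f_\mu$ is $k$-essential for all $\mu\geqslant\lambda$ and all $0\leqslant k\leqslant n+1$. In particular, both the dimension of $X_\lambda$ and the cohomological dimension of $\pi_1(X_\lambda)$ are at least $n+1$.
\end{theorem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $k\leqslant n$, suppose that all the maps $f_\mu$ are $k$-essential, and fix $\mu\geqslant\lambda$.

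Let $\mu'\geqslant\mu$ be an $n$-movability index for $\mu$, and use Equation \ref{eq: failure} to choose $\nu\geqslant\mu'$ with $H_\nu\subsetneq H_{\mu'}$. Let $\iota\colon Y\to X_{\mu'}$ be the inclusion of the $n$-skeleton, which is finite and connected. There is a pointed map $r\colon Y\to X_\nu$ with $p_{\mu\nu}r\simeq p_{\mu\mu'}\iota$. By cellular approximation, $p_{\mu'\nu}r$ is homotopic, relative to the base point, to $\iota e$ for a pointed cellular map $e\colon Y\to Y$. Then
\[
p_{\mu\mu'}\,\iota\, e\ \simeq\ p_{\mu\nu}\,r\ \simeq\ p_{\mu\mu'}\,\iota,
\]
and so $p_{\mu\mu'}\iota$ extends to a map $T(\mathrm{id},e)\to X_\mu$. Let $F$ be its composite with $f_\mu$. The restriction of $F$ to $Y$ is $f=f_{\mu'}\iota$.

Since $\iota$ is onto on fundamental groups, $f_*\pi_1(Y)=H_{\mu'}$. On the other hand,
\[
(fe)_*\pi_1(Y)=(f_\nu r)_*\pi_1(Y)\subseteq H_\nu\subsetneq H_{\mu'}.
\]
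Thus $F$ is compressing. As $k\leqslant n$, the restriction $\iota^*$ is injective on $H^k$ for any local coefficients, so $f$ is $k$-essential. Theorem \ref{thm: raising}, with $Z=Y$, $u=q=\mathrm{id}$ and $\varphi=v=e$, shows that $F$ is $(k+1)$-essential. Since $F$ factors through $f_\mu$, the same is true of $f_\mu$. This completes the induction.

Taking $\mu=\lambda$ and $k=n+1$, we find a module $M$ for which $H^{n+1}(G;M)\to H^{n+1}(X_\lambda;M)$ is non-zero. The last statement follows.
\end{proof}

\begin{theorem}\label{thm: main}
A continuum which is $n$-movable for every $n$ is pointed $1$-movable at each of its points. Every movable continuum is pointed movable at each of its points.
\end{theorem}

\begin{proof}
Take any $x\in X$ and any $\lambda$. Theorem \ref{thm: quantitative}, with $n\geqslant\max(1,\dim X_\lambda)$, shows that the fundamental pro-group stabilises at $\lambda$. This proves the first statement. A movable continuum is $n$-movable for every $n$, so the second follows from Proposition \ref{prop: correction}.
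\end{proof}

Note that the dimension of only one approximant is used at a time. This is why no bound on the dimension of $X$ is needed.

\subsection{Shape domination}

A continuum dominated by a pointed $1$-movable one need not be movable, and its approximants need carry no useful self-maps. We use instead a self-morphism of the dominating space. It is enough to have a domination up to any prescribed accuracy.

\begin{theorem}\label{thm: domination}
Let $X$ be a continuum. Suppose that for each $\mu$ there are a continuum $Z$, pointed $1$-movable at some point, and shape morphisms $a\colon X\to Z$ and $b\colon Z\to X$ with $p_\mu ba\simeq p_\mu$. Then $X$ is pointed $1$-movable at each of its points. In particular, this holds if $X$ is shape dominated by a pointed $1$-movable continuum.
\end{theorem}

\begin{proof}
Suppose that the fundamental pro-group of $(X,x)$ does not stabilise at $\lambda$. We show by induction that every $f_\mu$ is $k$-essential for every $k$, which is absurd for $k>\dim X_\lambda$. The case $k=0$ is trivial, so assume the statement for some $k$. By Lemma \ref{lem: universal}, the map $f_\lambda p_\lambda$ is $k$-essential.

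Fix $\mu\geqslant\lambda$, and take $Z$, $a$ and $b$ as in the hypothesis. Let $(Z_m,q_{mm'},q_m)$ be an expansion of $Z$, based at a point where $Z$ is pointed $1$-movable. Using (E1) and (E2), we choose three pointed maps in turn.

First, choose $b_\mu\colon Z_m\to X_\mu$ with $b_\mu q_m\simeq p_\mu b$, and put $f=f_\mu b_\mu$. By the Mittag-Leffler condition for $Z$ we may increase $m$, composing $b_\mu$ with a structure map, so that
\begin{equation}\label{eq: stable image}
(fq_{mm'})_*\pi_1(Z_{m'})=f_*\pi_1(Z_m)\qquad\text{for all } m'\geqslant m.
\end{equation}
Second, choose $\mu'\geqslant\mu$ and $a_m\colon X_{\mu'}\to Z_m$ with $a_mp_{\mu'}\simeq q_ma$. Then $b_\mu a_mp_{\mu'}\simeq p_\mu ba\simeq p_\mu$, so after increasing $\mu'$ we have
\begin{equation}\label{eq: first homotopy}
b_\mu a_m\simeq p_{\mu\mu'}.
\end{equation}
Third, take $\nu\geqslant\mu'$ with $H_\nu\subsetneq H_{\mu'}$, and choose $m'\geqslant m$ and $b_\nu\colon Z_{m'}\to X_\nu$ with $b_\nu q_{m'}\simeq p_\nu b$. After increasing $m'$ we have
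\begin{equation}\label{eq: second homotopy}
p_{\mu\nu}b_\nu\simeq b_\mu q_{mm'}.
\end{equation}

Let $u,v\colon Z_{m'}\to Z_m$ be pointed cellular approximations to $q_{mm'}$ and $a_mp_{\mu'\nu}b_\nu$, respectively. Equations \ref{eq: first homotopy} and \ref{eq: second homotopy} give $b_\mu v\simeq p_{\mu\nu}b_\nu\simeq b_\mu u$. So $b_\mu$ extends to a map $T(u,v)\to X_\mu$. Its composite $F$ with $f_\mu$ restricts to $f$ on $Z_m$.

We check that $F$ is compressing. The first condition of Definition \ref{def: compressing} is Equation \ref{eq: stable image}. By Equation \ref{eq: first homotopy}, the pointed maps $fa_m$ and $f_{\mu'}$ are freely homotopic, so the homomorphisms they induce differ by conjugation by some $\gamma\in G$. Therefore
\[
(fv)_*\pi_1(Z_{m'})\ \subseteq\ \gamma H_\nu\gamma^{-1}\ \subsetneq\ \gamma H_{\mu'}\gamma^{-1}\ =\ (fa_m)_*\pi_1(X_{\mu'})\ \subseteq\ f_*\pi_1(Z_m),
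\]
which gives the second condition.

Finally, put $q=q_{m'}$ and $\varphi=ab$. Then
\[
vq\simeq a_mp_{\mu'}b\simeq q_mab\simeq uq\varphi.
\]
Also $fuqa\simeq f_\mu p_\mu ba\simeq f_\lambda p_\lambda$ is $k$-essential, and hence so is $fuq$. By Theorem \ref{thm: raising}, $F$ is $(k+1)$-essential. So therefore is $f_\mu$, through which it factors.
\end{proof}

\subsection{Consequences}

A number of results which were previously available under pointed hypotheses now hold under unpointed ones.

\begin{corollary}
The one-point union of two movable continua, at any choice of points, is movable.
\end{corollary}

\begin{proof}
The one-point unions of their approximants form an expansion. By Theorem \ref{thm: main}, the maps and homotopies of Definition \ref{def: movable} can be taken to be pointed on each summand, and so they fit together.
\end{proof}

For metric continua we recall two published results. Krasinkiewicz \cite{Kra77} proved that a metric continuum is pointed $1$-movable if and only if it has the shape of a locally connected metric continuum. Krasinkiewicz \cite{Kra78} and McMillan \cite{McM} proved that any metric continuous image of a pointed $1$-movable metric continuum is pointed $1$-movable.

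\begin{corollary}\label{cor: metric}
Let $X$ be a metric continuum which is movable, or which is shape dominated by a locally connected metric continuum. Then
\begin{enumerate}
\item $X$ has the shape of a locally connected metric continuum;
\item every metric continuous image of $X$ is pointed $1$-movable;
\item the pointed shape of $(X,x)$ does not depend on $x$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm: main} or Theorem \ref{thm: domination}, $X$ is pointed $1$-movable. Parts (1) and (2) follow from the results just quoted.

For (3) we recall the usual argument. Take an expansion indexed by the natural numbers, with structure maps $p$, and let $x,x'\in X$. Choose a path $\omega_i$ in each $X_i$ from the image of $x$ to that of $x'$. A Mittag-Leffler tower has trivial $\il^1$ \cite[Chapter II]{MS}, so there are $h_i\in\pi_1(X_i)$ with $[\omega_i\cdot(p\omega_{i+1})^{-1}]=h_i^{-1}p_*(h_{i+1})$. After replacing $\omega_i$ by $h_i\cdot\omega_i$, the path $p\omega_{i+1}$ is homotopic to $\omega_i$ relative to its end points. Deforming the identity of $X_i$ along $\omega_i$ gives a pointed homotopy equivalence between the two based versions of $X_i$. By the compatibility of the paths, these equivalences commute with the structure maps up to pointed homotopy.
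\end{proof}

We end this section by returning to tilings. Let $\Omega_t=\il K_i$ be the translational hull of a tiling with finite point group $G$, with approximants as in \cite{HW}. The positive topological space group is $\Gamma_+=\il\pi_1((K_i\times EG)/G)$, and \cite[Section 5.3]{HW} provides an exact sequence
\[
1\lra\il\pi_1(K_i)\lra\Gamma_+\lra G\lra{\il}^1\pi_1(K_i).
\]
It is noted there that the last term is trivial when the hull has the shape of a finite complex.

\begin{corollary}
If $\Omega_t$ is movable, or is shape dominated by a locally connected metric continuum, then $\Gamma_+$ is an extension of $G$ by $\il\pi_1(K_i)$. Up to isomorphism it is independent of the base point in $\Omega_t$.
\end{corollary}

\begin{proof}
The tower $\pi_1(K_i)$ is Mittag-Leffler, so the last term is trivial. The compatible paths constructed in the proof of Corollary \ref{cor: metric} map to compatible paths in the spaces $(K_i\times EG)/G$. These identify the towers of fundamental groups at any two base points.
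\end{proof}

\section{Examples}\label{sec: examples}

We conclude with two examples marking the limits of these results. The first shows that Theorem \ref{thm: quantitative} is sharp for every $n$. In particular, no single value of $n$ suffices in the first statement of Theorem \ref{thm: main}. For $n=1$ the example is essentially that of Dydak \cite{Dyd77}.

\begin{example}
Thompson's group is
\[
\mathbf F=\langle x_0,x_1,\ldots\mid x_i^{-1}x_jx_i=x_{j+1}\text{ for } i<j\rangle.
\]
The endomorphism $\phi(x_i)=x_{i+1}$ is injective but not surjective, and $\phi^2(y)=x_0^{-1}\phi(y)x_0$ for all $y$ \cite{BG, FH}. By the theorem of Brown and Geoghegan \cite{BG} there is a $K(\mathbf F,1)$ complex $B$ with finite skeleta. Let $h\colon B\to B$ be a pointed cellular map inducing $\phi$. Then $h^2\simeq h$ by a cellular homotopy.

Let $P$ be the $(n+1)$-skeleton of $B$, and let $X$ be the limit of the tower in which every space is $P$ and every structure map is $h$. On the $n$-skeleton we have $h^2\simeq h$ by a homotopy inside $P$, and hence $h^j\simeq h$ there for all $j\geqslant1$. So $X$ is $n$-movable, with each map $r$ the inclusion of the $n$-skeleton. However, the images $\phi^j(\mathbf F)$ decrease strictly. The fundamental pro-group therefore fails to stabilise at an approximant of dimension $n+1$.
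\end{example}

The theorem of Hastings and Heller holds for all finite dimensional complexes, whether finite or not. Our second example shows that movability behaves differently, so that the finiteness used in the proof of Theorem \ref{thm: raising} is really needed.

\begin{example}
We define free groups $H_0\supset H_1\supset\cdots$, each with a basis $\{g_i\}\sqcup S_i$ where $S_i$ is non-empty. Let $H_0$ have rank two. Given $H_i$, let $H_{i+1}$ be the subgroup with basis
\[
\{\,g_i^{-j}\,y\,g_i^{\,j}\ :\ j\geqslant0,\ y\in S_i\,\}.
\]
Choose $g_{i+1}$ from among these elements with $j=0$, and let $S_{i+1}$ consist of all the others. Then $g_i\in H_i\setminus H_{i+1}$, while
\[
g_i^{-1}H_{i+1}g_i\subseteq\langle S_{i+1}\rangle\subseteq H_{i+2}.
\]
By induction, $H_{i+1}$ is conjugate in $H_i$ into $H_l$ for every $l>i$.

Realise the inclusions by a tower of connected countable graphs. Conjugate homomorphisms correspond to freely homotopic maps, so this tower is movable, with $i+1$ a movability index for $i$. It is not pointed $1$-movable, since the groups $H_i$ decrease strictly.
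\end{example}

\begin{thebibliography}{99}

\bibitem{Bie} R.~Bieri. \emph{Homological dimension of discrete groups}. Queen Mary College Mathematical Notes, London, second edition, 1981.

\bibitem{Bor69} K.~Borsuk. On movable compacta. \emph{Fund. Math.}, 66:137--146, 1969.

\bibitem{Bor70} K.~Borsuk. Some remarks concerning the shape of pointed compacta. \emph{Fund. Math.}, 67:221--240, 1970.

\bibitem{Bor75} K.~Borsuk. \emph{Theory of shape}. Monografie Matematyczne 59, PWN, Warsaw, 1975.

\bibitem{Bro} K.~S. Brown. \emph{Cohomology of groups}. Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{BG} K.~S. Brown and R.~Geoghegan. An infinite-dimensional torsion-free $FP_\infty$ group. \emph{Invent. Math.}, 77:367--381, 1984.

\bibitem{DR} A.~N. Dranishnikov and Yu.~B. Rudyak. On the Berstein--\v{S}varc theorem in dimension 2. \emph{Math. Proc. Cambridge Philos. Soc.}, 146:407--413, 2009.

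\bibitem{Dyd77} J.~Dydak. 1-movable continua need not be pointed 1-movable. \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.}, 25:559--562, 1977.

\bibitem{DS78} J.~Dydak and J.~Segal. \emph{Shape theory: an introduction}. Lecture Notes in Mathematics 688, Springer, 1978.

\bibitem{DS90} J.~Dydak and J.~Segal. A list of open problems in shape theory. In J.~van Mill and G.~M. Reed, editors, \emph{Open problems in topology}, pages 457--467. North-Holland, 1990.

\bibitem{FH} P.~Freyd and A.~Heller. Splitting homotopy idempotents II. \emph{J. Pure Appl. Algebra}, 89:93--106, 1993.

\bibitem{HH} H.~M. Hastings and A.~Heller. Homotopy idempotents on finite-dimensional complexes split. \emph{Proc. Amer. Math. Soc.}, 85:619--622, 1982.

\bibitem{HW} J.~Hunton and J.~J. Walton. Aperiodicity, rotational tiling spaces and topological space groups. \emph{Adv. Math.}, 388:107855, 2021.

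\bibitem{Kra77} J.~Krasinkiewicz. Local connectedness and pointed 1-movability. \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.}, 25:1265--1269, 1977.

\bibitem{Kra78} J.~Krasinkiewicz. Continuous images of continua and 1-movability. \emph{Fund. Math.}, 98:141--164, 1978.

\bibitem{MS} S.~Marde\v{s}i\'c and J.~Segal. \emph{Shape theory}. North-Holland Mathematical Library 26, North-Holland, 1982.

\bibitem{McM} D.~R. McMillan, Jr. One-dimensional shape properties and three-manifolds. In \emph{Studies in topology}, pages 367--381. Academic Press, 1975.

\end{thebibliography}

\end{document}
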